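# Local energy decay implies critical well-posedness for cubic Dirac equations on asymptotically flat space-times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove small data global well-posedness and scattering at the scale-critical regularity $H^1(\mathbb R^3)$ for the Soler and Thirring models, massive or massless, on time-dependent, long-range, asymptotically flat space-times. The metric may be large, provided that the linear Dirac equation satisfies local energy decay. We verify this condition for small perturbations of Minkowski space. The main tool is a lossless, global-in-time null form estimate, proved by an interaction Morawetz argument.

## 1. Introduction

We study
$$-i\gamma^\mu\nabla_\mu\Psi+m\Psi=F(\Psi),\qquad m\ge0,\tag{1.1}$$
on $(\mathbb R^{1+3},g)$. We say that $F$ is of *null type* if it is a linear combination of terms $(\overline\Psi\Gamma\Psi)\Gamma'\Psi$ with $\Gamma,\Gamma'\in\{1,\gamma^5\}$. This includes the Soler model and, by the Fierz identity, the Thirring model [5, Remark 1.2]. The critical Sobolev exponent is $s=1$.

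### Previous results

On Minkowski space, Machihara–Nakanishi–Ozawa [16] treated small data in $H^s$, $s>1$, for $m>0$. The critical case, for null type $F$, is due to Bejenaru–Herr [1] for $m>0$ and Bournaveas–Candy [2] for $m=0$. Candy–Herr [5] gave a unified proof. These critical results use null frame spaces or bilinear restriction theory for the constant coefficient flow.

On curved backgrounds, Cacciafesta–de Suzzoni–Meng [3] proved non-endpoint Strichartz estimates for static metrics. The strongest nonlinear statement is that of Herr–Hong [10]. It gives small data scattering in $H^s$ for $s>1$, $m>0$ and general cubic nonlinearities, on metrics $-dt^2+h(t,x)$ with $h-I=O(\epsilon\langle x\rangle^{-1})$ small. Cho [6] reports a gap in an earlier version of [10], and independently treats small perturbations that are $O(\langle x\rangle^{-\rho})$, $\rho>7/2$, for $m>0$ and $s>1+\frac5{2(\rho-1)}$. We use no result from either paper.

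To our knowledge, the critical case was open on curved backgrounds. So was the massless case for general data in any unweighted $H^s$. The variable coefficient null form theory of [9] is local in time and gives well-posedness above scaling.

### Results

Let
$$g=-\mathsf n^2dt^2+\mathsf h_{jk}(dx^j+\mathsf b^jdt)(dx^k+\mathsf b^kdt).$$
We identify $g$ with $(\mathsf n,\mathsf b,\mathsf h)$, assume that $\mathsf n$ and $\mathsf h$ are uniformly positive, and write $g_0$ for the Minkowski metric. For some $0<\delta\le1$ and some $\epsilon$, **not necessarily small**, we assume
$$|\partial_t^j\partial_x^\alpha(g-g_0)|\le\epsilon\langle x\rangle^{-\delta-j-|\alpha|},\qquad j\le1,\quad j+|\alpha|\le3.\tag{AF}$$
If $m>0$, we require as part of (AF) that $\delta=1$ and that $\mathsf n-1$ obeys these bounds with $\delta=2$.

Put $\psi=(\det\mathsf h)^{1/4}\Psi$. The linear equation becomes $L\psi=0$, with $L$ given in (2.1), and its propagator $S(t,s)$ is unitary on $L^2$. Let $w=\langle x\rangle^{-1-\delta}$. *Local energy decay* is the estimate
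$$\|\psi\|_{L^\infty H^1}+\|w^{1/2}\psi\|_{L^2H^1}\lesssim\|\psi(t_0)\|_{H^1}+\|w^{-1/2}L\psi\|_{L^2H^1},\tag{LE}$$
uniformly over time intervals $I$ and $t_0\in I$.

**Theorem 1.** *Let $m\ge0$, let $F$ be of null type, and assume (AF) and (LE). There is a Banach space $X\subset C_b(\mathbb R;H^1)$ such that, for all sufficiently small $\psi(0)\in H^1(\mathbb R^3)$, the Picard iterates for (1.1) converge in $X$ to a global solution. The solution is unique in a fixed ball of $X$ and depends real-analytically on the data. There are $\psi_\pm\in H^1$ with*
$$\|\psi(t)-S(t,0)\psi_\pm\|_{H^1}\to0\qquad(t\to\pm\infty).$$
*Moreover, solutions of the linear equation satisfy*
$$\|\overline\phi\,\Gamma\psi\|_{L^2(\mathbb R;H^1)}\lesssim\|\phi(0)\|_{H^1}\|\psi(0)\|_{H^1},\qquad\Gamma\in\{1,\gamma^5\}.\tag{1.2}$$

**Theorem 2.** *There is $\epsilon_0=\epsilon_0(m,\delta)>0$ such that (LE) holds if (AF) holds and one can take $\epsilon\le\epsilon_0$ outside a bounded time interval.*

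Thus Theorem 1 is unconditional for the metrics of [10], for every $m\ge0$. For $m=0$ it is unconditional for small perturbations with lapse, shift and any decay rate $\delta>0$. For other large metrics, (LE) remains a hypothesis.

Some structure in $F$ is necessary. The model nonlinearity of [10] admits no such result at $s=1$.

**Proposition 3.** *For $g=g_0$, $m\ge0$ and $F=(\Psi^\dagger\Psi)\gamma^0\Psi$, the cubic term of the Picard expansion at any time $T>0$ is unbounded on $H^1$.*

### Method

We record how well the charge density in each frequency sector of aperture $\sigma$ is transported along the sector's velocity. The metric and the nonlinearity together produce a total error $\sigma^{-7/4}$. An interaction functional turns this into a bilinear $L^2$ estimate that loses $\sigma^{-7/8}$, while the null form gains $\sigma$. A normal form then gives the orthogonality in frequency needed for $H^1$ rather than $B^1_{2,1}$.

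Estimate (1.2) is a curved, global version of the Klainerman–Machedon estimate [12]. Physical space proofs of bilinear estimates go back to [13, 8, 19]; see also [20, 15]. The idea of applying interaction identities to the nonlinear flow itself is used by Ifrim–Tataru [11]. Section 4 uses the outgoing parametrix idea of Metcalfe–Tataru [17] in a simple form.

## 2. Preliminaries

Constants may depend on $m$, $\delta$, the range of $g$, an upper bound for $\epsilon$ and, from Section 4 on, the constant in (LE). By unitarity, duality and interpolation, (LE) implies the same estimate with $H^s$ in place of $H^1$ for $|s|\le1$.

### Real form of the equation

We use a Majorana representation. Then $\alpha^a=\gamma^0\gamma^a$ is real symmetric, $J_1=i\beta=i\gamma^0$ is real antisymmetric, and the spin connection is real. In the orthonormal frame $\mathsf n^{-1}(\partial_t-\mathsf b\cdot\nabla)$, $\mathsf h^{-1/2}\nabla$, we have
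$$L=\partial_t+A^j\partial_j+mJ_1+B,\qquad A^j=\mathsf n(\mathsf h^{-1/2})^{aj}\alpha^a-\mathsf b^j.\tag{2.1}$$
Here $B$ is real, includes $m(\mathsf n-1)J_1$, and satisfies $|\partial_x^\alpha B|\lesssim\epsilon w\langle x\rangle^{-|\alpha|}$ for $|\alpha|\le2$. By charge conservation, $L-\partial_t$ is skew-symmetric.

Let $\iota=\alpha^1\alpha^2\alpha^3$ and $J_2=J_1\iota$. Both $J_1$ and $J_2$ are antisymmetric and anticommute with every $\alpha^a$. Also $\iota^2=-1$ and $\gamma^5=\pm i\iota$. Taking real and imaginary parts turns (1.1) into a system for two $\mathbb R^4$-valued spinors. Its nonlinearities are sums of terms
$$c(g)\,(\psi^1\cdot J\psi^2)\,J'\psi^3,\qquad J,J'\in\{J_1,J_2\},\quad c\text{ smooth}.\tag{2.2}$$

The form $\zeta\wedge\zeta'=\zeta\cdot J_1\zeta'-i\zeta\cdot J_2\zeta'$ is alternating and complex bilinear on $(\mathbb R^4,\iota)\cong\mathbb C^2$. The Plücker identity therefore gives
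$$|\zeta_1\wedge\zeta_2||\zeta_3\wedge\zeta|\le|\zeta_1\wedge\zeta_3||\zeta_2\wedge\zeta|+|\zeta_2\wedge\zeta_3||\zeta_1\wedge\zeta|.\tag{2.3}$$

### Weights and frequency decomposition

Write $\|f\|_W=\|w^{1/2}f\|_2$ and $\|f\|_{W^*}=\|w^{-1/2}f\|_2$. Fix an even function $k\approx\langle x\rangle^{-10}$ with integral one and Fourier support in the unit ball, and put $k_R=R^{-3}k(\cdot/R)$. Then
$$k_R*k_{R'}\lesssim k_{\max(R,R')},\qquad k_R*\langle x\rangle^{-\gamma}\approx(1+R+|x|)^{-\gamma}\quad(0<\gamma<3).$$
In particular, convolution with $k_R$ is uniformly bounded on $W$ and $W^*$. We also have
$$|g(t,x)-g(t,y)|\lesssim\epsilon|x-y|\sqrt{w(x)w(y)}.\tag{2.4}$$
To see this, let $|x|\le|y|$. Use the gradient bound if $|x-y|\le\langle y\rangle/2$, and $|g-g_0|\le\epsilon\langle\cdot\rangle^{-\delta}$ otherwise.

Let $P_\lambda=\varphi_\lambda(D)$, $\lambda\in2^{\mathbb Z}$, be radial Littlewood–Paley projections. Put $f_\lambda=P_\lambda f$ and $\tilde P_\lambda=P_{\lambda/2}+P_\lambda+P_{2\lambda}$. A function is *localized at frequency $\lambda$* if its Fourier support lies in $\lambda/8\le|\xi|\le8\lambda$. Let $\tilde\varphi_\lambda$ be a radial cutoff supported there and equal to one on $\lambda/4\le|\xi|\le4\lambda$.

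From Section 5 on, if $m>0$, we use only $\lambda\ge1$, with $P_1$ replaced by $P_{\le1}$ and the corresponding annuli by balls. The present section applies to both conventions.

Since $w^{\pm1}\in A_2$, weighted Littlewood–Paley theory [14] gives
$$\|w^{\pm1/2}f\|_{H^s}^2\approx\sum_\lambda\langle\lambda\rangle^{2s}\|w^{\pm1/2}f_\lambda\|_2^2.$$

### Calculus

A *symbol at frequency $\lambda$* is a function $p(g,\xi)$ supported in $|\xi|\approx\lambda$ and uniformly smooth in $(g,\xi/\lambda)$. We write $\mathrm{Op}(p)=p(g(t,x),D)$.

Put $\mathcal Kf=f+k_{1/\lambda}*f$. Call an operator $E$ *negligible* if
$$|Ef|\lesssim\epsilon\lambda^{-1}\mathcal K\big(w^{1/2}\,k_{1/\lambda}*(w^{1/2}\mathcal K|f|)\big).$$
By Young's inequality, such an operator satisfies
$$\lambda\|Ef\|_{W^*}+\lambda^{3/q-1/2}\|Ef\|_q\lesssim\epsilon\|f\|_W,\qquad2\le q\le\infty.\tag{2.5}$$
The operators $\mathrm{Op}(p)\mathrm{Op}(p')-\mathrm{Op}(pp')$ and $\mathrm{Op}(p)^*-\mathrm{Op}(p^*)$ are negligible. Indeed, each arises from replacing $g(y)$ by $g(x)$ in a kernel that decays rapidly at scale $1/\lambda$, so (2.4) applies.

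The matrix $A\cdot\xi+m\beta$ has upper eigenvalue and eigenprojection
$$\omega=-\mathsf b\cdot\xi+\sqrt{|\mathsf n\mathsf h^{-1/2}\xi|^2+m^2},\qquad\Pi=\frac12\Big(1+\frac{\alpha\cdot\mathsf n\mathsf h^{-1/2}\xi+m\beta}{\omega+\mathsf b\cdot\xi}\Big).$$
We write $\omega=\omega_0+\omega_1$, where $\omega_0=\sqrt{|\xi|^2+m^2}$. The symbols obtained by setting $m=0$ are denoted by $\omega_\infty$ and $\Pi_\infty$. Define
$$\mathcal L=\partial_t+i\,\mathrm{Op}(\omega),\qquad\mathcal P_\lambda=\mathrm{Op}(\Pi\tilde\varphi_\lambda)^*.$$
Then $\mathcal P_\lambda f$ is localized at frequency $\lambda$. After a cutoff, $(\omega-m)/\lambda$ is a symbol at frequency $\lambda$. Hence every localized $u$ satisfies
$$\tfrac d{dt}\|u\|_2^2=2\operatorname{Re}\langle\mathcal Lu,u\rangle+O(\epsilon\|u\|_W^2).\tag{2.6}$$

**Lemma 2.1.** *For $|s|\le1$,*
$$\sum_\lambda\langle\lambda\rangle^{2s}\|[L,P_\lambda]f\|_{W^*}^2\lesssim\epsilon^2\|w^{1/2}f\|_{H^s}^2.$$

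*Proof.* If $\lambda'\approx\lambda$, then (2.4) gives $\|[L,P_\lambda]f_{\lambda'}\|_{W^*}\lesssim\epsilon\|f_{\lambda'}\|_W$.

Otherwise, let $\mu\ll\Lambda$ be the smaller and the larger of $\lambda,\lambda'$. Only the parts of $A$ and $B$ at frequency about $\Lambda$ contribute. Taylor's formula gives
$$\Lambda|\tilde P_\Lambda A|+|\tilde P_\Lambda B|\lesssim\epsilon w\,(1+\Lambda\langle x\rangle)^{-2}\lesssim\epsilon w\langle\Lambda\rangle^{-1}(\Lambda\langle x\rangle)^{-1/4}.$$
Argue by duality, placing $\langle x\rangle^{-1/4}$ on the factor of frequency $\mu$. Since $k_{1/\mu}*(\langle x\rangle^{-1/2}w)\lesssim\mu^{1/2}w$, we obtain the bound $\epsilon\langle\Lambda\rangle^{-1}(\mu/\Lambda)^{1/4}\|f_{\lambda'}\|_W$. Schur's test finishes the proof. ∎

**Lemma 2.2.** *The operator $\mathcal P_\lambda-\mathrm{Op}(\Pi)\mathcal P_\lambda$ is negligible. If $\tilde\varphi_\lambda=1$ on the support of $\hat f$, then*
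$$\|\mathcal L\mathcal P_\lambda f-\mathcal P_\lambda Lf\|_{W^*}\lesssim\epsilon\|f\|_W.$$
*If in addition $f$ is real, then $f=2\operatorname{Re}\mathcal P_\lambda f$.*

*Proof.* The first claim follows from $\Pi^2=\Pi=\Pi^*$, and the last from $\overline{\Pi(-\xi)}=1-\Pi(\xi)$.

The operators $\partial_t\mathcal P_\lambda$ and $\mathcal P_\lambda B$ map $W$ to $W^*$ with norm $O(\epsilon)$. What remains is $i$ times
$$\mathrm{Op}(\omega-m)\mathcal P_\lambda-\mathcal P_\lambda\mathrm{Op}(A\cdot\xi)-\mathrm{Op}\big(m(\beta-1)\Pi\tilde\varphi_\lambda\big)^*.$$
Since $m(\beta-1)\Pi=(\omega-m-A\cdot\xi)\Pi$, this acts on $f$ as $\lambda$ times a negligible operator. ∎

## 3. Local energy decay

Put $s_\lambda=\lambda/(\lambda+m)$.

**Lemma 3.1.** *Suppose that $\delta=1$, or that $m=0$ and $\epsilon$ is small. If $u$ is localized at frequency $\lambda$ and $R\ge\max(1,1/\lambda)$, then*
$$\|u\|_{L^\infty L^2}^2+\frac{s_\lambda}R\iint\langle x/R\rangle^{-1-\delta}|u|^2\lesssim\|u(t_0)\|_2^2+\epsilon\|u\|_{L^2W}^2+\|\mathcal Lu\|_{L^2W^*}\|u\|_{L^2W}.$$

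*Proof.* The first term is controlled by (2.6). For the second, fix a small $c>0$ and split $u$ into finitely many smooth Fourier pieces $f$. Each is supported in a ball of radius $c\lambda$ about some $\xi_0=|\xi_0|\nu$, and
$$\|\mathcal Lf\|_{W^*}\lesssim\|\mathcal Lu\|_{W^*}+\epsilon\|u\|_W.$$
We may assume $R\ge1/(c\lambda)$. Let $a$ be a bounded function of $x\cdot\nu$ with derivative $a'=R^{-1}\langle x\cdot\nu/R\rangle^{-1-\delta}$. We differentiate $\int a|f|^2$ in time.

The linear Taylor polynomial of $\omega_0$ at $\xi_0$ contributes $|\nabla\omega_0(\xi_0)|\int a'|f|^2$, and $|\nabla\omega_0(\xi_0)|\approx s_\lambda$. After a cutoff, the Taylor remainder is $O(s_\lambda c^2\lambda)$ times a bump function at scale $c\lambda$. Its commutator with $a$ contributes $O(cs_\lambda)\int a'|f|^2$.

By (2.4) and Cauchy–Schwarz, the kernel of $a\,\mathrm{Op}(\omega_1)-\mathrm{Op}(\omega_1)^*a$ contributes at most
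$$C\epsilon\|f\|_W^2+cs_\lambda\int a'|f|^2+Cs_\lambda^{-1}\int|g-g_0|^2a'|f|^2.$$
If $\delta=1$, the last term is $O(\epsilon^2\|f\|_W^2)$, because $a'\lesssim s_\lambda$. In the other case it is absorbed. Now integrate in time. ∎

*Proof of Theorem 2.* On a bounded interval, (LE) follows from the standard $H^1$ energy estimate. By concatenation, we may therefore assume that $\epsilon$ is small. We work on a compact interval, so that all norms are finite.

For $R=\max(1,1/\lambda)$ we have $R^{-\delta}\lesssim s_\lambda$. Hence localized functions satisfy
$$\|u\|_W^2\lesssim\int(k_{1/\lambda}*w)|u|^2\lesssim\frac{s_\lambda}R\int\langle x/R\rangle^{-1-\delta}|u|^2.$$
For real $\psi$, Lemmas 3.1 and 2.2 then give
$$\|\psi_\lambda\|_{L^\infty L^2}+\|\psi_\lambda\|_{L^2W}\lesssim\|\psi_\lambda(t_0)\|_2+\|L\psi_\lambda\|_{L^2W^*}.$$
Square, sum with weights $\langle\lambda\rangle^2$, and absorb the commutators by Lemma 2.1. ∎

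From now on we assume (LE), and no smallness of $\epsilon$.

## 4. An $L^2L^\infty$ estimate with loss for $m>0$

For $m>0$ the null form does not vanish on parallel waves. The following estimate suffices to control the defect.

**Proposition 4.1.** *Let $m>0$ and $L\phi=0$. Then $\|\phi_{\le1}\|_{L^2L^\infty}\lesssim\|\phi(0)\|_2$, and*
$$\|\phi_\mu\|_{L^2L^\infty}\lesssim\mu^{4/3-s}\|\phi(0)\|_{H^s}\qquad(\mu\ge1,\ s=0,1).$$

*Proof.* We may take $\phi$ real. Let $\mu\in2^{\mathbb Z}$ and normalize
$$\|\phi_\mu\|_{L^\infty L^2}+\|\phi_\mu\|_{L^2W}+\|L\phi_\mu\|_{L^2W^*}\le1.$$
By (LE) and Lemma 2.1, it suffices to bound $\|\phi_\mu\|_{L^2L^\infty}$ by $\mu^{4/3}$ for $\mu\ge1$, and by $\mu^{1/2}$ for $\mu<1$.

Put $M=\max(1,\mu)$ and $Y=M^{10}$. In the variables $x'=\mu x$, $t'=\mu^2t/M$, the classical wave and Klein–Gordon dispersive estimates (see [18]) bound the $L^1\to L^\infty$ norm of the flat flow at frequency $\mu$ by a multiple of
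$$D(t')=\langle t'\rangle^{-1}\min(1,M\langle t'\rangle^{-1/2}).$$
Note that $\int D\lesssim\log(2M)$.

*The region $|x|\le Y/\mu$.* For $\mu<1$, the reproducing kernel gives $|\phi_\mu|\lesssim\mu^{1/2}\|\phi_\mu\|_W$ in this region.

Let $\mu\ge1$. Cover the region by space-time balls $\mathcal B$ of radius $\ell\approx c\mu^{-1/2}\langle x\rangle$ whose triples have bounded overlap. Let $\theta$ be a cutoff equal to one on $2\mathcal B$ and supported in $3\mathcal B$. On $\mathcal B$ we have
$$\phi_\mu=\tilde P_\mu(\theta\phi_\mu)+O(\|\phi_\mu(t)\|_W),$$
by the rapid decay of the kernel.

Let $L_0$ be $L-B$ with coefficients frozen at the centre of $\mathcal B$. The dispersive bound, $TT^*$ and Duhamel's formula give
$$\|\tilde P_\mu(\theta\phi_\mu)\|_{L^2L^\infty}^2\lesssim\mu^2\log(2\mu)\,\|L_0(\theta\phi_\mu)\|_{L^1L^2}^2.$$
Since $\mu\ell w\approx\ell^{-1}$,
$$\|L_0(\theta\phi_\mu)\|_{L^1L^2}^2\lesssim\iint_{3\mathcal B}\ell^{-1}\big(|\phi_\mu|^2+\mu^{-2}|\nabla\phi_\mu|^2\big)+\ell|L\phi_\mu|^2.$$
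By Lemma 3.1, applied to $O(\log2\mu)$ dyadic values of $R$, these integrals sum to $O(\mu^{1/2}\log2\mu)$. So this region contributes $\mu^{5/4}\log(2\mu)\lesssim\mu^{4/3}$.

*The region $|x|\ge Y/\mu$.* Split $\mathcal P_\mu\phi_\mu$ into finitely many pieces $u$, each with Fourier support in a small ball about some $|\xi_0|\nu$. Let $P$ be a real multiplier supported in a slightly larger ball, with $Pu=u$. Set
$$\mathcal Q=\tfrac12P\big(\mathrm{Op}(\omega_1)+\mathrm{Op}(\omega_1)^*\big)P.$$
By Section 2, $(\partial_t+i\omega_0(D)+i\mathcal Q)u=G$ with $\|G\|_{L^2W^*}\lesssim1$.

Pass to the variables $(t',x')$, preserving the $L^2_x$ norm, and drop the primes. Then $|\nabla\omega_0|\approx1$ on the support of $P$, and
$$\|\langle x\rangle^{-1}u\|_{L^2L^2}+\||x|G\|_{L^2L^2}\lesssim M^{1/2},\qquad|\partial_x^\alpha\partial_\xi^\gamma\omega_1|\lesssim M|x|^{-1-|\alpha|}\quad(|\alpha|\le2).$$
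We claim that for measurable $y(s)$ with $|y(s)|\ge Y$, and compactly supported $h$ with $\|h\|_{L^2}\le1$,
$$\Big|\int\overline{h(s)}\,u(s,y(s))\,ds\Big|\lesssim\log^{1/2}(2M).\tag{4.1}$$
Undoing the scaling then gives the sufficient bound $(\mu M\log2M)^{1/2}$. We argue componentwise and assume $y(s)\cdot\nu\ge0$. The other values of $s$ are treated backwards in time.

For $t\ge s$, put $\rho_s=|y(s)|+t-s$. There is $c>0$ such that $|y(s)+(t-s)\nabla\omega_0(\xi)|\ge4c\rho_s$ on the support of $P$. Split $\omega_1$ smoothly into parts supported in $|x|\le c\rho_s$ and $|x|\ge c\rho_s/2$. This gives $\mathcal Q=\mathcal Q_s^{\rm in}+\mathcal Q_s^{\rm out}$. Define $\Theta_s$ by
$$(\partial_t+i\omega_0(D)+i\mathcal Q_s^{\rm out})\Theta_s=0,\qquad\Theta_s(s)=P\delta_{y(s)}.$$
Its $L^2$ norm is conserved, and its Fourier support stays in that of $P$.

The operator $Z=x-y(s)-(t-s)\nabla\omega_0(D)$ commutes with $\partial_t+i\omega_0(D)$. Its first and second commutators with $\mathcal Q_s^{\rm out}$ have norm $O(M/\rho_s)$, because each factor $t-s$ comes with an $x$-derivative of the symbol. Energy estimates give
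$$\sum_{|\alpha|\le2}\|Z^\alpha\Theta_s\|_2\lesssim H:=\big(1+M\log(1+(t-s)/Y)\big)^2.$$
Thus $\Theta_s(t)=e^{-i(t-s)\omega_0(D)}f$ with $\|\langle x-y(s)\rangle^2f\|_2\lesssim H$. The flat dispersive estimate and non-stationary phase yield
$$\|\Theta_s\|_\infty\lesssim D(t-s)H,\qquad\|\Theta_s\|_{L^2(|x|\le2c\rho_s)}\lesssim H\rho_s^{-2}\lesssim M^2\rho_s^{-7/4}.\tag{4.2}$$
In particular $\|\langle x\rangle^{-1}\Theta_s\|_2\lesssim\rho_s^{-1}$, and
$$|\langle f,\mathcal Q_s^{\rm in}\Theta_s\rangle|\lesssim M^3\rho_s^{-7/4}\big\||x|^{-1}(k*|f|)\big\|_{L^2(|x|\le c\rho_s)}\lesssim M^3\rho_s^{-7/4}\|\langle x\rangle^{-1}f\|_2.\tag{4.3}$$

Let $s<s'<t$. Only the inner operators contribute to $\frac d{dt}\langle\Theta_s,\Theta_{s'}\rangle$. Using (4.2) and (4.3), and distinguishing which of $\rho_s,\rho_{s'}$ is larger, we find that this derivative is $O(M^5(\rho_s\rho_{s'})^{-5/4})$. At $t=s'$ the inner product is $O(\|\Theta_s(s')\|_\infty)$. Since $Y=M^{10}$, Schur's test gives
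$$\Big\|\int_{\mathcal E}h(s)\Theta_s(t)\,ds\Big\|_2\lesssim\log^{1/2}(2M)\,\|h\|_{L^2(\mathcal E)}\qquad\text{for }\mathcal E\subset(-\infty,t].\tag{4.4}$$

For large $T$,
$$u(s,y(s))=\langle u(T),\Theta_s(T)\rangle-\int_s^T\big(\langle u,i\mathcal Q_s^{\rm in}\Theta_s\rangle+\langle G,\Theta_s\rangle\big)dt.$$
In (4.1), the first term is controlled by (4.4), and the second by (4.3) and Young's inequality. For the third, frequency localization reduces matters to
$$\Big\|\langle x\rangle^{-1}\int_{s<t}h(s)\Theta_s(t)\,ds\Big\|_{L^2L^2}\lesssim M^{-1/2}.$$
Split the integral into dyadic pieces $T'\le Y+t-s<2T'$ with $T'\ge Y$. By (4.4), the region $|x|\ge cT'$ contributes $T'^{-1/2}\log^{1/2}(2M)$. By (4.2), its complement contributes $M^2T'^{-3/4}$. Summing over $T'$ proves (4.1). ∎

## 5. Transport of charge in frequency sectors

### Sectors

A dyadic number $\sigma\le2^{-10}$ is *admissible* for $\lambda$ if $m=0$, or if $m>0$ and $\sigma\ge1/\lambda$. Put $r=(\sigma\lambda)^{-1}$.

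Cover $S^2$ by $O(\sigma^{-2})$ boundedly overlapping caps $Q$ of radius $\sigma$ and centre $\nu_Q$. A multiplier $p(\xi)$ is *adapted to $Q$* if it is supported in
$$|\hat\xi-\nu_Q|\le2\sigma,\qquad\lambda/16\le|\xi|\le16\lambda,$$
where $\hat\xi=\xi/|\xi|$, and remains bounded under repeated application of $\lambda\nu_Q\cdot\partial_\xi$ and $\sigma\lambda\partial_\xi$. Its kernel is then bounded by a multiple of
$$\kappa_Q(y)=\sigma^2\lambda^3(1+\lambda|y\cdot\nu_Q|+|y|/r)^{-100}.$$
We have $\|\kappa_Q\|_1\lesssim1$ and $\kappa_Q\lesssim\sigma^{-1}k_r$.

A partition of unity subordinate to the caps gives real adapted multipliers $P_Q$ that sum to the identity on localized functions. Write $u_Q=P_Qu$ and $u_Q^*=\kappa_Q*|u_Q|$. Then $|u_Q|\lesssim u_Q^*$.

If a weight satisfies $\vartheta(x+y)\lesssim\langle y/r\rangle^C\vartheta(x)$, and the $p_Q$ are adapted, then
$$\sum_Q\int\vartheta|p_Q(D)f|^2\lesssim\int\vartheta|f|^2.\tag{5.1}$$
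For $\vartheta=\langle(x-x_0)/r\rangle^{2j}$, $j\in\mathbb Z$, this follows from Plancherel's theorem and duality. The general case follows by averaging in $x_0$. Taking $\vartheta=k_r(x_0-\cdot)$ and using Cauchy–Schwarz gives the pointwise bounds
$$\sum_Q(f_Q^*)^2\lesssim\sigma^{-1}k_r*|f|^2,\qquad\sum_Qf_Q^*\lesssim\sigma^{-3/2}(k_r*|f|^2)^{1/2}.\tag{5.2}$$

### Waves

A *test function* is a real function $a(x)$ with $|a|\le1$ and Fourier support in $|\xi|\le1/r$. Put
$$a^\sharp(x)=\sup_y\langle y/r\rangle^{-10}|\nabla a(x+y)|\lesssim r^{-1},\qquad\mathbf v_Q(t,x)=\nabla_\xi\omega_\infty(g(t,x),\nu_Q).$$

Let $u:I\to L^2$ be absolutely continuous on a compact interval and localized at frequency $\lambda$. Define $[u]$ as the infimum of the constants $C_u$ with the following three properties.

**(W1)** $\|u\|_{L^\infty L^2}+\|u\|_{L^2W}\le C_u$.

**(W2)** For each admissible $\sigma$ there are functions $e_Q(t)\ge0$ with $\sum_Q\int e_Q\le\sigma^{-7/4}C_u^2$ such that, for almost every $t$ and every test function $a$,
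$$\Big|2\operatorname{Re}\langle\partial_tu_Q,au_Q\rangle-\int\mathbf v_Q\cdot\nabla a\,|u_Q|^2\Big|\le C_0\sigma\int a^\sharp|u_Q|^2+e_Q(t).$$

**(W3)** For each $d\ge1$ there is a splitting $u=u'+u''$ into localized functions with
$$\|u''\|_{L^\infty L^2}+d^{1/2}\|u''\|_{L^2L^2}+d^{-1/2}\|\mathcal Lu'\|_{L^2L^2}\le C_u.$$

The constant $C_0$ is fixed by the proof of Lemma 5.1. We call $u$ a *wave* if $[u]<\infty$. The quantity $[\cdot]$ is homogeneous, and we never use a triangle inequality for it.

### Coefficients

Write $u^z=u(t,x-z)$. For functions depending on the parameter $z$, put
$$|||F|||_R^2=\int k_R(z)\,\|F(z)\|_{L^2_{t,x}}^2\,dz.$$
For an $\mathbb R^4$-valued function $\chi(t,x)$, define
$$\|\chi\|_{\mathcal A_\lambda}^2=\min(1,\lambda)\big(\|\chi\|_{L^\infty L^2}^2+\|\chi\|_{L^\infty L^6}^2\big)+\sup\,(\lambda R)^{-1/2}\,|||\chi\cdot\mathrm{Op}(\Pi)u^z|||_R^2.$$
The supremum is over $R\ge1/\lambda$, compact intervals, and waves $u$ at frequency $\lambda$ with $[u]\le1$.

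Suppose $\|\chi\|_{\mathcal A_\lambda}\le1$. If $E$ is negligible and $|F|\le|V||\chi|$, then (2.5) and Bernstein's inequality give, at fixed time,
$$\big\||\chi||Ef|\big\|_2\lesssim\|f\|_W,\qquad\|\hat F\|_{L^2(|\xi|\lesssim\lambda)}\lesssim\lambda^{1/2}\|V\|_2.\tag{5.3}$$

For fixed $(t,x)$, consider the function $f_x=\chi(t,x)\cdot\Pi(g(t,x),D)u$. It is localized at frequency $\lambda$, and
$$f_x(x-z)=\chi\cdot\mathrm{Op}(\Pi)u^z(t,x).\tag{5.4}$$
In particular $|f_x(x)|^2\lesssim(k_{1/\lambda}*|f_x|^2)(x)$. Together with Lemma 2.2 and (5.3), this shows that for real $\phi$,
$$\|\chi\cdot\phi_\lambda\|_{L^2_{t,x}}\lesssim\|\chi\|_{\mathcal A_\lambda}[\mathcal P_\lambda\phi_\lambda].\tag{5.5}$$

**Lemma 5.1.** *Let $\psi$ be real. Suppose that $L\psi_\lambda=G+P_\lambda(V\chi)$ on $I$, where $V$ is a real scalar function and $\|\chi\|_{\mathcal A_\lambda}\le1$. Then*
$$[\mathcal P_\lambda\psi_\lambda]\lesssim\mathcal D:=\inf_{t\in I}\|\psi_\lambda(t)\|_2+\|\psi_\lambda\|_{L^2W}+\|G\|_{L^2W^*}+\|V\|_{L^2_{t,x}}.$$

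*Proof.* Put $u=\mathcal P_\lambda\psi_\lambda$, $F=V\chi$ and
$$\mathcal S=\sup_{R\ge1/\lambda}(\lambda R)^{-1/4}|||\chi\cdot\mathrm{Op}(\Pi)u^z|||_R.$$
This is finite by Bernstein's inequality, since $I$ is compact. We prove $[u]^2\lesssim\mathcal D^2+\mathcal D\mathcal S$. Then $u$ is a wave, so $\mathcal S\le[u]$, and the lemma follows.

By Lemma 2.2 and the dual of the first bound in (5.3),
$$\mathcal Lu=G_1+\mathrm{Op}(\Pi\varphi_\lambda)^*F,\qquad\|G_1\|_{L^2W^*}\lesssim\mathcal D.$$
So (W1) follows from (2.6) and (5.4).

For (W2), put $g_r=k_r*g$, $w_r=k_r*w\lesssim w$ and $\Omega_r=\omega(g_r,D)$. By (AF) and (2.4),
$$|\nabla g_r|\lesssim w_r,\qquad|g-g_r|\lesssim r\sqrt{ww_r}.$$
We have
$$\partial_tu_Q=-i\Omega_ru_Q+H_Q+P_QG_1+P_Q\mathrm{Op}(\Pi\varphi_\lambda)^*F,$$
where
$$H_Q=iP_Q(\Omega_r-\mathrm{Op}(\omega))u+i[\Omega_r,P_Q]u.$$
We pair each of the four terms with $au_Q$.

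*The flux.* Write $\omega(g_r,\xi)=\mathbf v\cdot\xi+\varrho$, where $\mathbf v=\nabla_\xi\omega_\infty(g_r,\nu_Q)$. The linear part contributes
$$\int\operatorname{div}(a\mathbf v)|u_Q|^2=\int\mathbf v_Q\cdot\nabla a\,|u_Q|^2+O(\|u_Q\|_W^2).$$
After a cutoff, $\varrho$ and $\partial_g\varrho$ are $\lambda\sigma^2$ times real adapted multipliers. For $m>0$ this uses $1/\lambda\le\lambda\sigma^2$. Hence the kernel of $a\,\mathrm{Op}(\varrho)-\mathrm{Op}(\varrho)^*a$ is bounded by
$$C\sigma\,(a^\sharp+w_r)(x)\,\langle(x-y)/r\rangle^{11}\kappa_Q(x-y).$$
It contributes $O(\sigma\int a^\sharp|u_Q|^2+\|u_Q\|_W^2)$. The second term goes into $e_Q$, since (5.2) gives
$$\sum_Q\|u_Q\|_W^2\lesssim\sigma^{-1}\|u\|_W^2.\tag{5.6}$$

*The term $H_Q$.* If $|\nabla b|\le w_r$, then
$$\sum_Q\int w_r^{-1}|[P_Q,b]f|^2\lesssim r^2\int w_r|f|^2.$$
To see this, replace $b$ by $b-b(x_0)$, which is $O(rw_r(x_0)\langle(x-x_0)/r\rangle^3)$. Estimate both terms of the commutator by (5.1) against the weight $\langle(x-x_0)/r\rangle^{-20}$. Then integrate against $r^{-3}w_r(x_0)^{-1}dx_0$.

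On localized functions, $\Omega_r$ is a superposition of translations by $y$ whose coefficients have gradient $O(\lambda^4\langle\lambda y\rangle^{-20}w_r)$. Applying the last estimate to the commutator, and (5.1) to the other part of $H_Q$, we get
$$\sum_Q\int w_r^{-1}|H_Q|^2\lesssim\sigma^{-2}\|u\|_W^2.$$
By (5.1) again, $\sum_Q\int|H_Q||u_Q|\lesssim\sigma^{-1}\|u\|_W^2$.

*The term $G_1$.* Its contribution is at most $C\int|G_1|u_Q^*$. By (5.2), the sum over $Q$ is $O(\sigma^{-3/2}\|G_1\|_{W^*}\|u\|_W)$.

*The term $F$.* Let $K_Q(z)$ be the kernel of $P_Q$, and write $\mathrm{Op}(\Pi\varphi_\lambda)f=\int K(x,y)f^y\,dy$. We must estimate
$$\iint K_Q(z)\,\big\langle F,K(\cdot,y)\,a^{z+y}u_Q^{z+y}\big\rangle\,dy\,dz,$$
up to an immaterial conjugation of $K_Q$.

First replace $a^{z+y}$ by $a^z$. In the notation of (5.4), the result is bounded by
$$C\int|V(x)|\,(P_\lambda f_x)_Q^*(x)\,dx.$$
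By (5.2), its sum over $Q$ has time integral at most
$$C\sigma^{-3/2}\|V\|_{L^2_{t,x}}|||\chi\cdot\mathrm{Op}(\Pi)u^z|||_r\lesssim\sigma^{-7/4}\mathcal D\mathcal S.$$

The replacement error involves translates of $(a-a^{-y})u_Q$. These have Fourier support in a set $\tilde Q$, the $1/r$-neighbourhood of the sector, and the sets $\tilde Q$ have bounded overlap. Also
$$\|(a-a^{-y})u_Q\|_2\lesssim\lambda^{-1/2}\langle\lambda y\rangle^{11}\Big(\sigma\int a^\sharp|u_Q|^2\Big)^{1/2}.$$
So the error is at most $\sigma\int a^\sharp|u_Q|^2+Cd_Q^2$, where
$$d_Q=\lambda^{-1/2}\int\langle\lambda y\rangle^{11}\big\|1_{\tilde Q}(D)\big(K(\cdot,y)^*F\big)\big\|_2\,dy.$$
Minkowski's inequality, Plancherel's theorem and (5.3) give $\sum_Qd_Q^2\lesssim\|V(t)\|_2^2$. This proves (W2), with $C_0$ independent of $\psi$, $\lambda$ and $\sigma$.

*Proof of (W3).* If $V=0$, take $u''=0$. The lemma is then proved for $V=0$. By (LE), Lemma 2.1 and (5.5), every real solution of $L\phi=0$ therefore satisfies
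$$\|\chi\cdot\phi_\lambda\|_{L^2_{t,x}}\lesssim\|\phi(t)\|_2.$$
For general $V$, let $t_0=\min I$ and
$$\zeta(t)=\int_{t_0}^te^{-d(t-s)}S(t,s)P_\lambda F(s)\,ds.$$
By duality,
$$\|\zeta(t)\|_2^2\lesssim\int_{t_0}^te^{-2d(t-s)}\|V(s)\|_2^2\,ds.$$
Hence $\|\zeta\|_{L^\infty L^2}+d^{1/2}\|\zeta\|_{L^2L^2}\lesssim\mathcal D$. Take $u''=\mathcal P_\lambda\tilde P_\lambda\zeta$. Since
$$L(\psi_\lambda-\tilde P_\lambda\zeta)=G+d\tilde P_\lambda\zeta-[L,\tilde P_\lambda]\zeta,$$
Lemmas 2.1 and 2.2 give the bound for $\mathcal Lu'$. ∎

## 6. Transversal interactions

Let $K\ge2^{10}$ be a large dyadic constant, chosen in the next proof. For caps of radius $\sigma$, write $Q\sim Q'$ if
$$K\sigma\le|\nu_Q-\nu_{Q'}|\le10K\sigma.$$
For a wave $u$ and a subinterval $I$, choose $e_Q$ as in (W2) with $C_u=2[u]$, and set
$$\mathcal M_Q(u,I)=\sup_I\|u_Q\|_2^2+\int_I\big(e_Q+\|u_Q\|_W^2\big)dt.$$
By (W2) with $a=1$,
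$$\sum_Q\mathcal M_Q(u,I)\lesssim[u]^2+\int_I\sum_Q\big(e_Q+\|u_Q\|_W^2\big)dt.\tag{6.1}$$
By (5.6), the last integral over the whole time interval is $O(\sigma^{-7/4}[u]^2)$.

**Lemma 6.1.** *Let $u,v$ be waves at frequencies $\lambda,\mu$, let $\sigma$ be admissible for both, and let $Q\sim Q'$. Then, uniformly in $R>0$,*
$$|||1_I\,(u_Q^*)^z\,v_{Q'}^*|||_R^2\lesssim\min(\lambda,\mu)^2\,\mathcal M_Q(u,I)\,\mathcal M_{Q'}(v,I).$$

*Proof.* Put $d=|\nu_Q-\nu_{Q'}|$, $e=(\nu_Q-\nu_{Q'})/d$ and $Z=\mathbf v_Q(t,x)-\mathbf v_{Q'}(t,x)$. Then $|Z|\lesssim d$, and the shift cancels in $Z$. With lengths and angles taken in the metric $\mathsf G=\mathsf n^2\mathsf h^{-1}$,
$$Z\cdot(\nu_Q-\nu_{Q'})=(|\nu_Q|_{\mathsf G}+|\nu_{Q'}|_{\mathsf G})\big(1-\cos\angle_{\mathsf G}(\nu_Q,\nu_{Q'})\big)\approx d^2.$$
Thus $Z\cdot e\gtrsim d$ at every point, even for large metrics.

Let $\theta$ be smooth, increasing from $0$ to $1$ on $[-1,1]$, and constant elsewhere. For a small $c>0$ independent of $K$, put
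$$a_0(x)=\theta\Big(\frac{x\cdot e}{c|x|}\Big),\qquad b_0(x)=\frac1{c|x|}\theta'\Big(\frac{x\cdot e}{c|x|}\Big).$$
Then $\nabla a_0=b_0\,(e-(\hat x\cdot e)\hat x)$, and $|\hat x\cdot e|\le c$ on the support of $b_0$.

Let $R'=\max\big(R,(\sigma\min(\lambda,\mu))^{-1}\big)$, $a=k_{R'}*a_0$ and $b=k_{R'}*b_0$. The translates and reflections of $a$ are test functions for both waves. Moreover
$$a^\sharp\lesssim b,\qquad Z\cdot\nabla a\gtrsim K\sigma b,\qquad R'^2k_{R'}(x)\lesssim b(x)\lesssim|x|^{-1},$$
where the middle inequality holds for every value of $Z$.

Consider
$$\mathcal I(t)=\iint a(x-y)|u_Q(x)|^2|v_{Q'}(y)|^2\,dx\,dy.$$
Apply (W2) in each variable. By (2.4),
$$|\mathbf v_{Q'}(x)-\mathbf v_{Q'}(y)|\,b(x-y)\lesssim w(x)+w(y).$$
We obtain
$$\begin{aligned}\mathcal I'\ge{}&(c_1K-C_1C_0)\,\sigma\iint b(x-y)|u_Q(x)|^2|v_{Q'}(y)|^2\\&-C\big(e_Q+\|u_Q\|_W^2\big)\|v_{Q'}\|_2^2-C\big(e_{Q'}+\|v_{Q'}\|_W^2\big)\|u_Q\|_2^2,\end{aligned}$$
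with $c_1,C_1$ independent of $K$. Fix $K$ large and integrate over $I$:
$$\sigma R'^2\int_I\iint k_{R'}(x-y)|u_Q(x)|^2|v_{Q'}(y)|^2\lesssim\mathcal M_Q(u,I)\,\mathcal M_{Q'}(v,I).$$

Finally, use $(u_Q^*)^2\lesssim\kappa_Q*|u_Q|^2$ and the same bound for $v$. Apply $\kappa\lesssim\sigma^{-1}k_r$ only to the factor of lower frequency. The quantity in the lemma is then at most $C\sigma^{-1}$ times the triple integral above. Since $(\sigma R')^{-1}\le\min(\lambda,\mu)$, the lemma follows. ∎

We say that a wave $v$ at frequency $\mu\ge1$ has *size $c$* if $\mu[v]\le c$ and $\mathcal Lv=f'+f''$ with
$$\mu\|f'\|_{L^2L^2}+\mu^{1/2}\|f''\|_{L^2L^2}+\mu^{5/8}\|f''\|_{L^{8/5}L^2}\le c.\tag{6.2}$$

**Lemma 6.2 (almost orthogonality).** *Let $u$ be a wave at frequency $\lambda$ with $[u]\le1$. Let $v^1,v^2$ have size $1$ and frequencies $1\le\mu_1\le\mu_2\le2^{-10}\lambda$. Let $\sigma$ be admissible for all three frequencies, and let $Q\sim Q'$. For adapted multipliers $p,q_1,q_2$, let $U$ be a component of $p(D)u_Q^z$ and $v_i$ a component of $q_i(D)v^i_{Q'}$. Then, for every subinterval $I$ and $R\ge1/\lambda$,*
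$$\Big|\int k_R(z)\int_I\!\int|U|^2v_2\overline{v_1}\,dx\,dt\,dz\Big|\lesssim\lambda R\,\sigma^{-C}(\mu_1/\mu_2)^{1/8}.$$

*Proof.* In this proof, constants may contain a fixed power of $\sigma^{-1}$. All norms and inner products include the $L^2(k_R\,dz)$ average. We have $\|v_i\|_{L^\infty_{t,x}}\lesssim\mu_i^{1/2}$.

Apply (W3) with $d=\mu_2$, and split $U=U'+U''$ accordingly. By (2.4), commuting $\mathrm{Op}(\omega)$ with translation by $z$ costs $\lambda|z|$ from $W$ to $L^2$. Therefore
$$|||U''|||\lesssim\mu_2^{-1/2},\qquad\|U'\|_{L^\infty L^2}+|||w^{1/2}U'|||\lesssim1,\qquad|||\mathcal LU'|||\lesssim\lambda R\,\mu_2^{1/2}.$$
By Lemma 6.1 and the first of these bounds,
$$|||Uv_i|||+|||U'v_i|||\lesssim1.\tag{6.3}$$
This remains true if the modulus of each factor is convolved with a rapidly decaying kernel at its own frequency scale. Replacing $|U|^2$ by $|U'|^2$ changes the integral by at most
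$$|||U''|||\;\|v_1\|_\infty\big(|||Uv_2|||+|||U'v_2|||\big)\lesssim(\mu_1/\mu_2)^{1/2}.$$
It remains to estimate $\langle U'v_2,Y\rangle$, where $Y=U'v_1$.

For a symbol $b(g,\xi,\eta)$, let $B_b$ be the bilinear multiplier with $g$ frozen at the output point. Put
$$\Phi=\omega(\xi+\eta)-\omega(\xi)-\omega(\eta).$$
On the two sectors at frequencies $\lambda$ and $\mu_i$, the function $\Phi/\mu_i$ is uniformly smooth in $(g,\xi/\lambda,\eta/\mu_i)$. Also $|\Phi|\ge c\sigma^2\mu_i$ there. Indeed, the shift cancels, and $E_\xi=(|\xi|_{\mathsf G}^2+m^2)^{1/2}$ satisfies
$$(E_\xi+E_\eta)^2-E_{\xi+\eta}^2\ge2|\xi|_{\mathsf G}|\eta|_{\mathsf G}\big(1-\cos\angle_{\mathsf G}(\xi,\eta)\big).$$

Let $\tilde{\mathcal L}$ be $\mathcal L$ with $\omega$ cut off smoothly outside $\lambda/32\le|\xi|\le32\lambda$. It is skew-adjoint up to an $L^2$-bounded operator. For normalized smooth $b$ supported in the two sectors,
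$$\tilde{\mathcal L}B_b(U',v_i)=iB_{\Phi b}(U',v_i)+B_b(\mathcal LU',v_i)+B_b(U',\mathcal Lv_i)+\mathcal E,\tag{6.4}$$
where
$$|||\mathcal E|||\lesssim|||w^{1/2}U'|||\,\|v_i\|_\infty\lesssim\mu_i^{1/2}.$$
Indeed, $\mathcal E=0$ for constant $g$. In general, $\mathcal E$ consists of the term containing $\partial_tg$ and the errors from freezing $g$ at the output point in the three copies of $\omega$. By (2.4), each freezing gains the inverse of the relevant frequency, which cancels the size of $\omega$.

First take $i=1$ and let $b$ be a cutoff equal to one on the Fourier supports. Then (6.2)–(6.4) and Bernstein's inequality give
$$|||\tilde{\mathcal L}Y|||\lesssim\lambda R\,(\mu_1\mu_2)^{1/2}.$$
Also $|||Y|||\lesssim1$ and $\|Y\|_{L^\infty L^2}\lesssim\mu_1^{1/2}$. By interpolation, $\|Y\|_{L^{8/3}L^2}\lesssim\mu_1^{1/8}$.

Next take $i=2$ and let $b$ be such a cutoff divided by $i\Phi$, so that $b$ has size $\mu_2^{-1}$. Put $Z=B_b(U',v_2)$. Then $|||Z|||\lesssim\mu_2^{-1}$, $\|Z\|_{L^\infty L^2}\lesssim\mu_2^{-1/2}$, and
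$$U'v_2=\tilde{\mathcal L}Z-B_b(\mathcal LU',v_2)-B_b(U',\mathcal Lv_2)-\mathcal E,\qquad|||\mathcal E|||\lesssim\mu_2^{-1/2}.$$
We pair each term with $Y$.

- For $\tilde{\mathcal L}Z$, integrate by parts. The bulk and boundary terms are $O(\lambda R(\mu_1/\mu_2)^{1/2})$.
- For $B_b(\mathcal LU',v_2)$, group $v_2$ with the factor $U'$ of $Y$ and use (6.3). This gives $\mu_2^{-1}|||\mathcal LU'|||\,\|v_1\|_\infty\lesssim\lambda R(\mu_1/\mu_2)^{1/2}$.
- Split $\mathcal Lv_2$ as in (6.2), including the commutator with the multipliers in $f'$. The terms with $f'$ and $\mathcal E$ contribute $O(\mu_2^{-1/2})$, which suffices because $\mu_1\ge1$.
- Finally, $\|B_b(U',f'')\|_{L^{8/5}L^2}\lesssim\mu_2^{-1+3/2-5/8}=\mu_2^{-1/8}$. We pair this with $Y\in L^{8/3}L^2$. ∎

**Proposition 6.3.** *Let $u$ be a wave at frequency $\lambda$, and let $\sigma$ be admissible for all frequencies involved.*

*(a) If $v$ is a wave at frequency $\mu$, then for all $R>0$, and also without translations,*
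$$|||\sum_{Q\sim Q'}(u_Q^*)^zv_{Q'}^*|||_R\lesssim\sigma^{-7/8}\min(\lambda,\mu)[u][v].$$

*(b) Let $v^\mu$ have frequency $\mu$ and size $c_\mu$, where $\mu$ ranges over a set of dyadic numbers in $[1,2^{-10}\lambda]$. For uniformly adapted multipliers and $R\ge1/\lambda$,*
$$|||\sum_{Q\sim Q'}|p_Q(D)u_Q^z|\,\Big|\sum_\mu q_{\mu,Q'}(D)v^\mu_{Q'}\Big|\,|||_R\lesssim\sigma^{-7/8}\log^{1/2}(\lambda R/\sigma)\,[u]\,\|c\|_{\ell^2}.$$

*Proof.* (a) Normalize $[u]=[v]=1$. By (6.1), time can be divided into $O(\sigma^{-7/4})$ intervals $I$ on which
$$\sum_Q\mathcal M_Q(u,I)+\sum_{Q'}\mathcal M_{Q'}(v,I)\lesssim1.$$
Each cap has $O(1)$ partners. On each interval, Lemma 6.1 and Cauchy–Schwarz therefore give the bound $\min(\lambda,\mu)$. Square-sum over the intervals. Letting $R\to0$ removes the translation.

(b) Normalize $[u]=\|c\|_{\ell^2}=1$. Divide time in the same way, now requiring $\sum_{\mu,Q'}\mu^2\mathcal M_{Q'}(v^\mu,I)\lesssim1$. Fix $I,Q,Q'$ and expand the square of the sum over $\mu$. Use Lemma 6.1 for frequencies whose ratio is at most $2^j$, and Lemma 6.2 for the others. The squared norm is at most
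$$Cj\,\mathcal M_Q(u,I)\sum_\mu\mu^2\mathcal M_{Q'}(v^\mu,I)+C\lambda R\,\sigma^{-C}2^{-j/8}.$$
Choose $j\approx\log(\lambda R/\sigma)$ so that the last term is at most $\sigma^4$. Then sum as in (a). ∎

## 7. Proof of Theorem 1

We work on $[0,\infty)$ with real spinors. Negative times are treated symmetrically.

### The spaces

Define
$$n_\lambda(f)=\inf\big\{\|V\|_{L^2_{t,x}}\|\chi\|_{\mathcal A_\lambda}:P_\lambda f=P_\lambda(V\chi)\big\},$$
$$\|f\|_N=\|\langle\lambda\rangle n_\lambda(f)\|_{\ell^2}+\big\|\lambda^{5/8}\|f_\lambda\|_{L^{8/5}L^2}\big\|_{\ell^2}+\|f\|_{L^{8/5}L^2}+m\|f\|_{L^1L^2}.$$
The last term is absent if $m=0$.

Suppose that $|f\cdot\zeta|\le\sum_j|V_j||\chi_j\cdot\zeta|$ pointwise for all $\zeta\in\mathbb R^4$. Then
$$n_\lambda(f)\le\sum_j\|V_j\|_{L^2_{t,x}}\|\chi_j\|_{\mathcal A_\lambda}.\tag{7.1}$$
Indeed, rescale so that $\|V_j\|=\|\chi_j\|$, and put $V=(\sum V_j^2)^{1/2}$ and $\chi=f/V$. Then $|\chi\cdot\zeta|^2\le\sum|\chi_j\cdot\zeta|^2$ for real, and hence for complex, $\zeta$. This gives $\|\chi\|_{\mathcal A_\lambda}^2\le\sum\|\chi_j\|_{\mathcal A_\lambda}^2$.

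In particular $n_\lambda$ is countably subadditive, so $N$ is a Banach space. Let $X$ be the Banach space of $\psi\in C([0,\infty);L^2)$ with finite norm
$$\|\psi\|_X=\|\psi(0)\|_{H^1}+\|L\psi\|_N.$$

### An angular partition

Write $1=\sum_\sigma\theta_\sigma(\nu,\nu')$ for $\nu\ne\nu'$ in $S^2$. Here $\theta_\sigma$ is smooth at scale $\sigma$ and supported in $2K\sigma\le|\nu-\nu'|\le8K\sigma$. Only pairs $Q\sim Q'$ meet this support.

Let $b(t,x,\nu,\nu')$ be bounded and uniformly smooth at scale $\sigma$ in $(\nu,\nu')$. On $Q\times Q'$ it has a Fourier expansion
$$b=\sum_{(j,j')\in\mathbb Z^6}b_{jj'}(t,x)\,e^{ij\cdot\nu/\sigma}e^{ij'\cdot\nu'/\sigma}\tag{7.2}$$
with uniformly rapidly decreasing coefficients. After cutoffs, the exponentials are adapted multipliers, with bounds polynomial in $j,j'$. The coefficients do not depend on the frequencies. So both parts of Proposition 6.3 apply to the bilinear operator with symbol $(b\theta_\sigma)(t,x,\hat\xi,\hat\eta)$, also when the second factor is conjugated.

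If $m>0$ and the smaller frequency is $\mu_*>K$, we combine the inadmissible scales $\sigma<1/\mu_*$ into one *diagonal piece*. It is smooth at scale $1/\mu_*$ and supported in $|\nu-\nu'|\lesssim1/\mu_*$.

### Linear estimates

**Proposition 7.1.** *Let $\|\psi\|_X\le1$ and $v^\mu=\mathcal P_\mu\psi_\mu$.*

*(i) We have $\psi\in C_b([0,\infty);H^1)$ with norm $O(1)$, and $S(0,t)\psi(t)$ converges in $H^1$ as $t\to\infty$.*

*(ii) There is a sequence $c_\mu$ with $\|c\|_{\ell^2}\lesssim1$ such that $\langle\mu\rangle[v^\mu]\le c_\mu$ on every compact interval. For $\mu\ge1$, the wave $v^\mu$ has size $c_\mu$.*

*(iii) If $m>0$, then $\|\psi_\mu\|_{L^2L^\infty}\lesssim\mu^{2/5}$.*

*(iv) We have $\|\psi_\mu\|_{L^8L^\infty}\lesssim\mu^{3/8}$.*

*Proof.* Let $f=L\psi$. Choose representations $P_\lambda f=P_\lambda(V_\lambda\chi_\lambda)$ with $\|\chi_\lambda\|_{\mathcal A_\lambda}\le1$ and $\sum\langle\lambda\rangle^2\|V_\lambda\|^2\lesssim1$.

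(i) Let $\phi$ be real, with $\|\phi(t_0)\|_{H^{-1}}+\|w^{-1/2}L\phi\|_{L^2H^{-1}}\le1$. By (LE), Lemma 2.1, and Lemma 5.1 with $V=0$,
$$\sum_\lambda\langle\lambda\rangle^{-2}[\mathcal P_\lambda\phi_\lambda]^2\lesssim1.$$
So (5.5) gives, for every interval $I$,
$$\Big|\int_I\langle f,\phi\rangle\,dt\Big|\lesssim\Big(\sum_\lambda\langle\lambda\rangle^2\|V_\lambda\|_{L^2(I\times\mathbb R^3)}^2\Big)^{1/2}.\tag{7.3}$$
By duality, $\|\psi\|_{L^\infty H^1}+\|w^{1/2}\psi\|_{L^2H^1}\lesssim1$. The right side of (7.3) also bounds $\|\int_IS(0,t)f\,dt\|_{H^1}$. It tends to zero as $I$ shrinks to a point or moves to infinity, which proves (i).

(ii) Apply Lemma 5.1 with $G=[L,P_\mu]\psi$, and sum by Lemma 2.1. For (6.2), take $f''=\mathcal P_\mu f_\mu$, and use Lemma 2.2 and (5.3).

(iii) As in (i), for $s=0,1$,
$$\Big\|\int_IS(0,t)f_\lambda\,dt\Big\|_{H^s}\lesssim\lambda^s\min\big(\|V_\lambda\|_{L^2(I\times\mathbb R^3)},\|f\|_{L^1(I;L^2)}\big).$$
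Apply the Christ–Kiselev decomposition [7] to the Duhamel integral of $f_\lambda$, using the finite measure $(\lambda^2\|V_\lambda(t)\|_2^2+\|f(t)\|_2)\,dt$. Generation $j$ consists of at most $2^j$ source intervals of measure $O(2^{-j})$, with disjoint target intervals.

By Proposition 4.1, the contribution of $f_\lambda$ to $\|\psi_\mu\|_{L^2L^\infty}$ is at most
$$C\mu^{4/3-s}\lambda^s\sum_{j\ge0}2^{j/2}\min(\lambda^{-1}2^{-j/2},2^{-j})\lesssim\mu^{4/3-s}\lambda^{s-1}\log(2\lambda).$$
Take $s=1$ for $\lambda\le\mu$ and $s=0$ for $\lambda>\mu$. The sum, together with the free part, is $O(\mu^{1/3}\log^2(2\mu))$.

(iv) Decompose $v^\mu\otimes v^\mu$ by the angular partition. By Proposition 6.3(a) and Bernstein's inequality, the piece at scale $\sigma$ has $L^2L^\infty$ norm $O(\sigma^{-7/8}\mu^{1/2})$. By Bernstein's inequality in each sector, it has $L^\infty_{t,x}$ norm $O(\sigma^2\mu)$. Its $L^4L^\infty$ norm is therefore $O(\sigma^{9/16}\mu^{3/4})$, which is summable in $\sigma$.

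Let $m>0$. The diagonal piece has $L^\infty_{t,x}$ norm $O(\mu^{-1})$. By (5.2) and (iii), it has $L^1L^\infty$ norm $O(\mu^{9/5})$. So its $L^4L^\infty$ norm is $O(1)$. For $\mu\le K$, use (iii) and Bernstein's inequality directly. ∎

### The null form estimate

**Proposition 7.2.** *For $J\in\{J_1,J_2\}$, $\lambda'\ge1$ and all $\lambda$,*
$$\|J\psi_{\le\lambda'}\|_{\mathcal A_\lambda}\lesssim\min(1,\lambda)^{1/4}\big(1+\lambda'/\langle\lambda\rangle\big)^{1/2}\|\psi\|_X.$$

*Proof.* Normalize $\|\psi\|_X=1$. The Lebesgue norms are controlled by Proposition 7.1(i). Let $[u]\le1$ and $R\ge1/\lambda$. We estimate
$$|||\sum_{\mu\le\lambda'}J\psi_\mu\cdot\mathrm{Op}(\Pi)u^z|||_R.$$
Put $\mu_*=\min(\lambda,\mu)$. By Lemma 2.2,
$$\psi_\mu=2\operatorname{Re}\big(\mathrm{Op}(\Pi)v^\mu+E\psi_\mu\big)$$
with $E$ negligible. Using (2.5), and placing the factor of lower frequency in $L^\infty_x$, we see that $E\psi_\mu$ contributes $O(\mu_*^{1/2}\langle\mu\rangle^{-1})$.

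Suppose $m>0$. If $\mu_*\le K$, the whole term is $O(\mu^{2/5})$ by Proposition 7.1(iii). Otherwise, we replace both copies of $\Pi$ by $\Pi_\infty$, at cost $O(\mu_*^{-1}\mu^{2/5})$.

For every $m\geq0$, since $\Pi_\infty$ is real symmetric, we are left with bilinear expressions in $u^z$ and $v^\mu$, or its conjugate, with symbol
$$\Pi_\infty(g,\hat\xi)\,J\,\Pi_\infty(g,\hat\eta).$$
This vanishes when $\hat\xi=\hat\eta$, because $J$ anticommutes with the $\alpha^a$. On the support of $\theta_\sigma$ it is therefore $\sigma$ times a symbol of the form (7.2).

By Proposition 6.3(b), the admissible scales and the frequencies $1\le\mu\le2^{-10}\lambda$ together contribute at most
$$C\sum_\sigma\sigma^{1/8}\log^{1/2}(\lambda R/\sigma)\lesssim(\lambda R)^{1/4}.$$
By Proposition 6.3(a), every other frequency contributes $O(\mu_*\langle\mu\rangle^{-1})$ at the admissible scales. These latter terms and the terms containing $E$ sum to $O(\min(1,\lambda)^{1/4})$.

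For $m>0$ there remains the diagonal piece, whose symbol has size $1/\mu_*$. Apply Cauchy–Schwarz in the caps, using orthogonality for $u$ and (5.2) for $v^\mu$. This gives
$$\mu_*^{-1}\|u\|_{L^\infty L^2}\,\mu_*^{1/2}\|v^\mu\|_{L^2L^\infty}\lesssim\mu_*^{-1/2}\mu^{2/5}.$$
All the terms specific to $m>0$ obey this bound. Its sum over $1\le\mu\le\lambda'$ is $O((1+\lambda'/\lambda)^{1/2})$. ∎

Let $\psi^1,\psi^2$ lie in the unit ball of $X$. From now on, the dyadic piece with index $\lambda'=1$ means $P_{\le1}$. By (5.5) and Propositions 7.1 and 7.2, for $1\le\lambda''\le\lambda'$,
$$\|\psi^1_{\lambda'}\wedge\psi^2_{\le\lambda''}\|_{L^2_{t,x}}\le d_{\lambda'}/\lambda',\qquad\|d\|_{\ell^2}\lesssim1.\tag{7.4}$$
For $\lambda'=1$, the factor $\min(1,\lambda)^{1/4}$ is used to sum the low frequencies. The product in (7.4) has frequency $O(\lambda')$. Summing gives $\|\psi^1\wedge\psi^2\|_{L^2H^1}\lesssim1$, which implies (1.2).

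### The trilinear estimate

Let $T=(\psi^1\cdot J\psi^2)J'\psi^3$, with $\|\psi^i\|_X\le1$. We claim that
$$\|c(g)T\|_N\lesssim1.\tag{7.5}$$

Write $T=\sum_{\lambda'\ge1}T_{\lambda'}$ according to the largest input frequency. Each $T_{\lambda'}$ is a sum of at most three terms. In each, one factor is $\psi^i_{\lambda'}$ and the other two are truncated at frequency $\lambda'$ or $\lambda'/2$.

We have $|T\cdot\zeta|\le|\psi^1\wedge\psi^2||\psi^3\wedge\zeta|$, and the same holds for each of these terms. If the high frequency factor is the third one, we apply (2.3). In every case the high frequency factor is then paired with another input. By (7.4), we obtain a bound with $O(1)$ terms,
$$|T_{\lambda'}\cdot\zeta|\le\sum_jV_j|\chi_j\cdot\zeta|,\qquad\|V_j\|_{L^2_{t,x}}\lesssim d_{\lambda'}/\lambda',$$
where each $\chi_j$ has the form $J\psi^i_{\le\lambda''}$ with $\lambda''\le\lambda'$.

For any bounded scalar function $c$, (7.1) and Propositions 7.1 and 7.2 now give
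$$n_\lambda(cT_{\lambda'})\lesssim\|c\|_\infty\min(1,\lambda)^{1/4}\big(1+\lambda'/\langle\lambda\rangle\big)^{1/2}\frac{d_{\lambda'}}{\lambda'},$$
$$\|cT_{\lambda'}\|_{L^{8/5}L^2}\lesssim\|c\|_\infty\lambda'^{-5/8}d_{\lambda'}.$$
If $m>0$, they also give $\|cT_{\lambda'}\|_{L^1L^2}\lesssim\|c\|_\infty\lambda'^{-3/5}$.

These bounds control the last two terms of the $N$ norm. By Schur's test, they control the contribution of $\lambda'\ge2^{-6}\lambda$ to the first two terms. If $\lambda'<2^{-6}\lambda$, then in $P_\lambda(c(g)T_{\lambda'})$ we may replace $c(g)$ by $(1-P_{\le\lambda/16})c(g)=O(\lambda^{-2})$, and these terms are summable as well. This proves (7.5).

By (2.2) and (7.5), the Duhamel map is the sum of the free solution and a bounded cubic polynomial on $X\times X$. For small data it is a contraction on a small ball, and its fixed point depends analytically on the data. Continuity in $H^1$ and scattering follow from Proposition 7.1(i) and the uniform boundedness of $S(t,0)$ on $H^1$. Theorem 1 is proved. ∎

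## 8. Proof of Proposition 3

The argument adapts the Klainerman–Machedon counterexample to the $L^2L^\infty$ estimate [12]. Let $S(t)$ be the flat propagator. Suppose that
$$\mathcal C(f)=\int_0^TS(-t)\big(|S(t)f|^2S(t)f\big)\,dt$$
satisfies $\|\mathcal C(f)\|_{H^1}\lesssim\|f\|_{H^1}^3$. By polarization,
$$\int_0^T\!\!\int|Sf|^2|Sh|^2\le\operatorname{Re}\langle D\mathcal C(f)h,h\rangle\lesssim\|f\|_{H^1}^2\|h\|_{H^1}\|h\|_{H^{-1}}.$$

Take $h=e^{i\lambda x_1}a(x)\zeta$, where $a$ is a Schwartz function, $|\zeta|=1$ and $\alpha^1\zeta=\zeta$. As $\lambda\to\infty$, we have $|S(t)h|\to|a(x-te_1)|$ in $L^2$, and $\|h\|_{H^1}\|h\|_{H^{-1}}\to\|a\|_2^2$. Letting $|a|^2$ tend to a point mass gives, for $f$ with compact Fourier support,
$$\int_0^T|S(t)f(te_1)|^2\,dt\lesssim\|f\|_{H^1}^2.$$

Now let $\hat f=\xi_1^{-2}\Pi(\xi)\zeta$ on the set
$$\{C\le\xi_1\le M,\ \xi_2^2+\xi_3^2\le\xi_1/C\},$$
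and $\hat f=0$ elsewhere. Here $C=C(m,T)$ is large, so that the phase $t(\xi_1-\omega_0(\xi))$ is small on this set for $0\le t\le T$. Then $|S(t)f(te_1)|\gtrsim\log M$, while $\|f\|_{H^1}^2\lesssim\log M$. Letting $M\to\infty$ gives a contradiction. ∎

With extra angular regularity, by contrast, critical results without null structure are available on flat space; see [4] and the references there.
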